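\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\reg}{\operatorname{reg}}

\begin{document}
\title{Cube testing and the UMD property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Calder\'on--Zygmund operators characterize UMD spaces. On any doubling metric measure space without atoms, such an operator $T$ is bounded on $L^p(X)$ for some Banach space $X$ that is \emph{not} UMD if and only if it is a norm limit of regular operators on $L^2$. This happens if and only if its kernel and the cube testing averages $\langle T\one_I,\one_I\rangle/\mu(I)$ satisfy a Carleson packing condition. In particular, Bourgain's theorem on the necessity of UMD for the Hilbert transform holds for every nondegenerate kernel.

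One direction rests on the inequality
\[
\CC_T^{\,2}\,\beta_p(X)\leq 2^{10}\,\NN_{T,p}(X)^2 ,
\]
where $\beta_p(X)$ is the UMD constant, $\NN_{T,p}(X)$ is the norm of $T$ on $L^p(X)$, and $\CC_T$ is a scalar testing characteristic. This inequality holds for every bounded operator on every $\sigma$-finite measure space. It also shows that UMD is necessary for each nonscalar translation and dilation invariant operator on a homogeneous group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction: operators that detect UMD}

Let $(S,\mu)$ be a $\sigma$-finite measure space, let $1<p<\infty$, and let $T$ be a bounded operator on $L^p(\mu)$. For a complex Banach space $X$ put
\[
\NN_{T,p}(X)\equiv\sup\left\{\|(T\otimes \mathrm{Id}_X)f\|_{L^p(\mu;X)}: f\in L^p(\mu)\otimes X,\ \|f\|_{L^p(\mu;X)}\le1\right\}.
\]
Finiteness of this number is a geometric property of $X$, and one would like to know which property it is. For singular integrals the candidate is UMD. Let $\beta_p(X)$ be the least constant in
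\begin{equation}\label{umd}
\Big\|\sum_{k=1}^N\eps_k\,d_k(r_1,\dots,r_{k-1})\,r_k\Big\|_{L^p(X)}\le\beta_p(X)\Big\|\sum_{k=1}^N d_k(r_1,\dots,r_{k-1})\,r_k\Big\|_{L^p(X)},
\end{equation}
where the $r_k$ are independent random signs, the $d_k$ are $X$-valued functions, and $\eps_k=\pm1$. The space $X$ is UMD when $\beta_p(X)<\infty$. This does not depend on $p$, and \eqref{umd} then holds for all martingales \cite[Chapter 4]{HNVW}.

We say that $T$ \emph{detects UMD} if every $X$ with $\NN_{T,p}(X)<\infty$ is UMD. Burkholder \cite{Bur} proved that the Hilbert transform extends to every UMD space, and Bourgain \cite{Bou} proved that it detects UMD. The first of these theorems holds for all Calder\'on--Zygmund operators, by the work of Figiel \cite{Fig}. The second cannot. Indeed, recall that an operator $R$ is \emph{regular} if $|Rf|\le P|f|$ for some bounded positive operator $P$, and write $\|R\|_{\reg}$ for the infimum of the norms of such $P$. Then
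\begin{equation}\label{regular}
\NN_{R,p}(X)\le\|R\|_{\reg}\qquad\text{for every Banach space }X,
\end{equation}
see \cite{Pis}, and convolution with a smooth bump is a regular Calder\'on--Zygmund operator. This leaves the following problem.

\begin{description}
\item[The converse to Figiel's theorem] Which Calder\'on--Zygmund operators detect UMD? In particular, does every operator with a nondegenerate kernel do so?
\end{description}

Necessity of UMD has been established for a number of special classes. Guerre-Delabri\`ere \cite{Gue} treated imaginary powers of the Laplacian. Geiss, Montgomery-Smith and Saksman \cite{GMS} treated homogeneous Fourier multipliers, and Castro and Hyt\"onen \cite{CaHy} treated inequalities between partial derivatives. Imaginary powers of the Hermite, Laguerre and Ornstein--Uhlenbeck operators are considered in \cite{BCCR,Nee}. These proofs either use Fourier multipliers or reduce to a known case by rescaling. We know of no earlier answer for general kernels, even nondegenerate kernels on the line.

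In Theorem \ref{main} of Section \ref{s:main} we give a complete answer, on any doubling metric measure space without atoms. The obstruction \eqref{regular} is essentially the only one: a Calder\'on--Zygmund operator detects UMD \emph{if and only if} it lies at positive distance from the regular operators on $L^2(\mu)$. Moreover, this can be decided by inspecting the size of the kernel and testing on cubes. Arendt and Voigt \cite{ArVo} showed that the Hilbert transform lies at positive distance from the regular operators. Thus, within the Calder\'on--Zygmund class, their conclusion and Bourgain's are equivalent.

Our strategy for necessity is to test $T$ on randomly rotated step functions. Averaging over the rotations turns an arbitrary operator into a martingale multiplier, with no error term, and so takes the place of the Fourier transform in Bourgain's argument. Random signs are used in a similar way to diagonalize operators in factorization problems for the Haar system; see \cite{Lec}. The outcome is Theorem \ref{cut}, which assumes nothing about a kernel.

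In the other direction we must produce a Banach space. In Section \ref{s:reg} we approximate $T$ by regular operators, using the decomposition of Figiel \cite{Fig} and Beylkin, Coifman and Rokhlin \cite{BCR}. In Section \ref{s:space} we combine a variant of Qiu's iterated lattices \cite{Qiu} with interpolation between the $L^2$ norm and the regular norm, an idea central to Pisier's memoir \cite{Pis}.

\section{Preliminaries: Calder\'on--Zygmund operators and testing characteristics}

We use the bilinear pairing $\langle f,g\rangle=\int fg\,d\mu$ and write $T^t$ for the transpose. We write $f_A$ for the average of $f$ on $A$, and abbreviate $\NN_{T,2}$ to $\NN_T$. Unmarked norms of scalar operators are taken on $L^2(\mu)$. Constants in $\lesssim$ and $\approx$ may depend on the underlying space and on $T$. Any further dependence is shown by a subscript.

\subsection{The operators}

Except in Theorem \ref{cut}, Lemma \ref{average} and the definition of $\CC_T$, we assume that $(S,d)$ is a metric space and that $\mu$ is a Borel measure without atoms satisfying
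\[
0<\mu(B(x,2r))\le C\mu(B(x,r))<\infty .
\]
Put $V(x,y)=\mu(B(x,d(x,y)))$. A \emph{Calder\'on--Zygmund operator} is a bounded operator $T$ on $L^2(\mu)$ such that
\begin{equation}\label{rep}
\langle Tf,g\rangle=\iint K(x,y)f(y)g(x)\,d\mu(y)\,d\mu(x)
\end{equation}
whenever $f,g\in L^2(\mu)$ have bounded supports at positive distance. Here $|K(x,y)|\lesssim V(x,y)^{-1}$ and, for some $\alpha>0$,
\begin{equation}\label{smooth}
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\lesssim\Big(\frac{d(x,x')}{d(x,y)}\Big)^{\alpha}\frac1{V(x,y)}\quad\text{if }d(x,x')\le\tfrac12d(x,y).
\end{equation}

We use three known facts about these operators. First, $T\one\in BMO$. Second, finiteness of $\NN_{T,p}(X)$ does not depend on $p\in(1,\infty)$, by the Calder\'on--Zygmund decomposition; see \cite{GLY}. Third, $\NN_{T,p}(X)<\infty$ for every UMD space $X$; see \cite{Fig} for $\mathbb R^n$ and \cite{MuPa,Mar} for metric spaces. Consequently, a Calder\'on--Zygmund operator that detects UMD is bounded on $L^p(\mu;X)$ exactly when $X$ is UMD.

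\subsection{Dyadic cubes and Carleson families}

Fix a system $\D=\bigcup_{k\in\mathbb Z}\D_k$ of Christ's cubes \cite{Chr}. The $\D_k$ are nested countable partitions of $S$, up to null sets, into open sets. There are constants $0<\delta<1$ and $a,C,\gamma>0$ such that each $I\in\D_k$, with $\ell(I)\equiv\delta^k$, has a center $c_I$ and satisfies
\begin{equation}\label{cubes}
B(c_I,a\ell(I))\subset I\subset B(c_I,C\ell(I)),\qquad
\mu\{x\in I: d(x,S\setminus I)\le t\ell(I)\}\le Ct^{\gamma}\mu(I).
\end{equation}
Cubes are labelled by their generation. For cubes, $I\subset J$ means that $I$ is $J$ or a descendant of $J$. Each cube has boundedly many children, all of measure comparable to its own.

Let $\E_k$ be the conditional expectation onto $\D_k$, let $\mathbb D_k=\E_{k+1}-\E_k$, and let $\Delta_I=\one_I\mathbb D_k$ for $I\in\D_k$. The integral of $V(x,\cdot)^{-1}$ over an annulus $\{r<d(x,\cdot)\le2r\}$ is bounded. Summing over annuli and using \eqref{cubes}, we get
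\begin{equation}\label{hardy}
\int_I\int_{\{y\notin I:\ d(x,y)\le t\ell(I)\}}\frac{d\mu(y)\,d\mu(x)}{V(x,y)}\lesssim t^\gamma\mu(I),\qquad0<t\le1 .
\end{equation}
By dominated convergence, \eqref{rep} therefore holds for the indicators of any two disjoint cubes.

A family $\F$ of cubes is \emph{Carleson} if $\sum_{I\in\F,\,I\subset Q}\mu(I)\le C\mu(Q)$ for all cubes $Q$. The following properties are standard.

\begin{enumerate}
\item[(C1)] Let $\F_n(Q)$ consist of the members of $\F$ strictly below $Q$ that have exactly $n-1$ members of $\F$ strictly between themselves and $Q$. If $\mu(\bigcup\F_N(Q))\le\frac12\mu(Q)$ for all $Q\in\F$, then iteration shows that $\F$ is Carleson with constant $2N$.
\item[(C2)] If $\F$ is Carleson, so is the family $\F^{(m)}$ obtained by adding all ancestors and descendants within $m$ generations.
\item[(C3)] Let $\F$ be Carleson, let $L\ge1$, and let $\phi_I\ge0$ be supported in $I$ with $\int\phi_I^4\,d\mu\le\mu(I)$. Then the positive operator $Pf=\sum_{I\in\F}\phi_I\,f_{B(c_I,L\ell(I))}$ is bounded on $L^2(\mu)$. Its bound depends only on $L$, the Carleson constant and the space.
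\end{enumerate}
For (C3), H\"older's inequality and the Carleson embedding theorem bound $|\langle Pf,g\rangle|$ by a multiple of $\int Mf\,(M|g|^{4/3})^{3/4}d\mu$, where $M$ is the Hardy--Littlewood maximal operator.

\subsection{The testing characteristics}

To each cube $I$ we attach a kernel size and a testing average,
\begin{align*}
\kappa(I)&\equiv\sup\big\{V(x,y)\big(|K(x,y)|+|K(y,x)|\big):x\in I,\ \delta\ell(I)\le d(x,y)\le\ell(I)\big\},\\
\lambda(I)&\equiv\frac{\langle T\one_I,\one_I\rangle}{\mu(I)},
\end{align*}
with $\sup\emptyset=0$. We put $\lambda_k=\sum_{I\in\D_k}\lambda(I)\one_I$, so that $|\lambda_k|\le\|T\|$.

The next characteristic makes sense for any bounded operator on $L^p(\mu)$. Let $0<\mu(\Omega)<\infty$. Let $\PP$ and $\PP'$ be finite measurable partitions of $\Omega$, with $\PP'$ refining $\PP$. Define
\[
\cut(\PP,\PP')\equiv\frac1{\mu(\Omega)}\sum_{A\in\PP}\ \max_{E,F}|\langle T\one_E,\one_F\rangle| ,
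\]
where $E$ and $F$ range over \emph{disjoint} subsets of $A$ that are unions of cells of $\PP'$. This quantity is at most the norm of $T$, and it does not decrease when $\PP'$ is refined. A \emph{chain} is a sequence $\PP_0,\dots,\PP_N$ of such partitions of one set $\Omega$, each refining its predecessor. The \emph{cut characteristic} of $T$ is
\[
\CC_T\equiv\inf_{N\ge1}\ \sup_{\Omega,\ \PP_0,\dots,\PP_N}\ \min_{1\le k\le N}\cut(\PP_{k-1},\PP_k).
\]

We will build chains as follows. Suppose that each of $\G_1,\dots,\G_N$ is a finite family of disjoint subsets of $\Omega$, and that each $A\in\G_k$ contains disjoint sets $E_A$ and $F_A$. Suppose also that each member of $\G_{k+1}$ lies in $E_A$, in $F_A$, or in $A\setminus(E_A\cup F_A)$ for some $A\in\G_k$. Put $\G_{N+1}=\emptyset$. Let $\PP_k$ be generated by the members of $\G_1,\dots,\G_{k+1}$ together with the sets $E_A,F_A$ for $A\in\G_1\cup\dots\cup\G_k$. Each $A\in\G_k$ is then a cell of $\PP_{k-1}$, and so
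\begin{equation}\label{nested}
\cut(\PP_{k-1},\PP_k)\ge\frac1{\mu(\Omega)}\sum_{A\in\G_k}|\langle T\one_{E_A},\one_{F_A}\rangle| .
\end{equation}

\section{Main results: detecting UMD}\label{s:main}

\begin{theorem}\label{main}
For a Calder\'on--Zygmund operator $T$ and $1<p<\infty$, the following are equivalent.
\begin{enumerate}
\item $T$ is bounded on $L^p(\mu;X)$ for some Banach space $X$ that is not UMD.
\item $\CC_T=0$.
\item For every $\eps>0$ there is a Carleson family $\F\subset\D$ such that
\begin{enumerate}
\item $\kappa(I)\le\eps$ for all $I\notin\F$, and
\item $|\lambda(I)-\lambda(J)|\le\eps$ whenever $I\subset J$ and no cube $Q$ with $I\subset Q\subsetneq J$ belongs to $\F$.
\end{enumerate}
\item $T$ is a limit of regular operators in the operator norm of $L^2(\mu)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{nondeg}
Let $T$ be a Calder\'on--Zygmund operator such that
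\[
\limsup_{y\to x}V(x,y)\big(|K(x,y)|+|K(y,x)|\big)>0
\]
for all $x$ in a set of positive measure. Then $T$ is bounded on $L^p(\mu;X)$ if and only if $X$ is UMD.
\end{corollary}

Indeed, almost every point lies in only finitely many cubes of positive generation from a given Carleson family, so (3a) fails for small $\eps$. The corollary covers the nondegenerate kernels of Stein \cite[Chapter V]{Ste} and of Hyt\"onen \cite{Hyt}. It covers the Cauchy and Riesz transforms of any Ahlfors regular set on which they are $L^2$ bounded. It also covers the Calder\'on commutator of any nonconstant Lipschitz function on the line.

Theorem \ref{main} is the combination of the next three results. The first gives (1)$\Rightarrow$(2) and contains the main idea.

\begin{theorem}\label{cut}
Let $\mu$ be any $\sigma$-finite measure, let $1<p<\infty$, and let $T$ be any bounded operator on $L^p(\mu)$ with $\CC_T>0$. Then for every Banach space $X$,
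\[
\beta_p(X)\le\Big(\frac{32\,\NN_{T,p}(X)}{\CC_T}\Big)^2 .
\]
If $\langle Tf,g\rangle=\langle f,Tg\rangle$ for all integrable simple $f,g$, then also $\beta_p(X)\le16\,\NN_{T,p}(X)/\CC_T$.
\end{theorem}

\begin{theorem}\label{structure}
For a Calder\'on--Zygmund operator, (2) implies (3), and (3) implies (4).
\end{theorem}

\begin{theorem}\label{space}
Let $T$ be a norm limit of regular operators on $L^2(\mu)$, and suppose that $\NN_T(Y)<\infty$ for every UMD space $Y$. Then $\NN_T(X)\le5\|T\|$ for some Banach lattice $X$ that is not UMD.
\end{theorem}

In this section we prove Theorem \ref{cut} and the first half of Theorem \ref{structure}.

\subsection{Averaging over rotations}

Give $\Gamma=\{1,i,-1,-i\}$ the uniform probability. Each $f:\Gamma^N\to X$ has a unique expansion
\[
f(z)=f_0+\sum_{k=1}^N\sum_{j=1}^3f_{k,j}(z_1,\dots,z_{k-1})\,z_k^{\,j}.
\]
For $v=(v_1,\dots,v_N)$ with $v_k=(v_{k,1},v_{k,2},v_{k,3})\in\mathbb C^3$, define the martingale multiplier
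\[
M_vf=\sum_{k,j}v_{k,j}f_{k,j}\,z_k^{\,j}.
\]

\begin{lemma}\label{average}
Let $T$ be as in Theorem \ref{cut}, let $\PP_0,\dots,\PP_N$ be a chain on $\Omega$, and let $\chi_k:\Omega\to\Gamma$ be constant on the cells of $\PP_k$. Put
\[
m_0=\frac{\langle T\one_\Omega,\one_\Omega\rangle}{\mu(\Omega)},\qquad
m_{k,j}=\frac1{\mu(\Omega)}\sum_{A\in\PP_{k-1}}\big\langle T(\one_A\chi_k^{\,j}),\one_A\chi_k^{-j}\big\rangle .
\]
Then $f\mapsto m_0f_0+M_mf$ has norm at most $\NN_{T,p}(X)$ on $L^p(\Gamma^N;X)$.
\end{lemma}

\begin{proof}
For $1\le k\le N$ and $A\in\PP_{k-1}$, let $\zeta_{k,A}$ be independent and uniform on $\Gamma$. Write $\mathbf E$ for the expectation over these variables. Put
\[
Z_k(x)=\zeta_{k,A}\,\chi_k(x)\qquad\text{for }x\in A\in\PP_{k-1}.
\]
For each fixed $x\in\Omega$, the vector $Z(x)$ is uniform on $\Gamma^N$. Given $f:\Gamma^N\to X$ and $g:\Gamma^N\to X^*$, the random simple functions $\Phi=\one_\Omega\,f(Z)$ and $\Psi=\one_\Omega\,g(Z)$ therefore satisfy
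\[
\mathbf E\|\Phi\|_p^p=\mu(\Omega)\|f\|_p^p,\qquad \mathbf E\|\Psi\|_{p'}^{p'}=\mu(\Omega)\|g\|_{p'}^{p'} .
\]
By H\"older's inequality,
\begin{equation}\label{holder}
|\mathbf E\langle T\Phi,\Psi\rangle|\le\NN_{T,p}(X)\,\mu(\Omega)\|f\|_p\|g\|_{p'} .
\end{equation}

On $A\in\PP_{k-1}$ the vector $(Z_1,\dots,Z_{k-1})$ has a constant value $Z_{<k}(A)$, which depends only on rotations of levels less than $k$. Expanding $g=g_0+\sum g_{l,h}\,z_l^{-h}$, we obtain
\begin{align*}
\Phi&=f_0\one_\Omega+\sum_{k,j}\sum_{A\in\PP_{k-1}}f_{k,j}(Z_{<k}(A))\,\zeta_{k,A}^{\,j}\,\one_A\chi_k^{\,j},\\
\Psi&=g_0\one_\Omega+\sum_{l,h}\sum_{B\in\PP_{l-1}}g_{l,h}(Z_{<l}(B))\,\zeta_{l,B}^{-h}\,\one_B\chi_l^{-h}.
\end{align*}
Consider one pair of terms in $\mathbf E\langle T\Phi,\Psi\rangle$, counting the constant terms as level $0$. If $k>l$, then $\zeta_{k,A}^{\,j}$ has mean zero and is independent of every other factor, so the pair contributes nothing. The same holds if $k<l$. If $k=l\ge1$, then $\zeta_{k,A}^{\,j}\zeta_{k,B}^{-h}$ is independent of the other factors, and it has mean zero unless $A=B$ and $j=h$. Since $Z_{<k}(A)$ is uniform on $\Gamma^{k-1}$, what remains is
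\[
\mathbf E\langle T\Phi,\Psi\rangle=\mu(\Omega)\Big(m_0\langle f_0,g_0\rangle+\sum_{k,j}m_{k,j}\int_{\Gamma^{k-1}}\langle f_{k,j},g_{k,j}\rangle\Big)
=\mu(\Omega)\int_{\Gamma^N}\langle m_0f_0+M_mf,\,g\rangle .
\]
Now use \eqref{holder} and take the supremum over $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cut}]
Write $\NN=\NN_{T,p}(X)$. Fix $N$ and $0<\eps<\CC_T$, and take a chain with $\cut(\PP_{k-1},\PP_k)\ge\eps$ for $1\le k\le N$.

Let $W_k\subset\mathbb C^3$ be the set of vectors $m_k$ produced by the possible choices of $\chi_k$, and let $U_k$ be the convex hull of $W_k-W_k$. The functions $\chi_k$ can be chosen independently of one another. Subtracting two instances of Lemma \ref{average} and using convexity, we find that $\|M_v\|\le2\NN$ whenever $v_k\in U_k$ for all $k$. Each $U_k$ is stable under multiplication by $[-1,1]$. Splitting into real and imaginary parts then gives
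\begin{equation}\label{four}
\|M_{(t_kv_k)_k}\|\le4\NN\qquad\text{for } v_k\in U_k\text{ and } t_k\in\mathbb C,\ |t_k|\le1 .
\end{equation}

We claim that $U_k$ contains a vector $v_k$ with $|v_{k,1}|\ge\eps/4$. For $A\in\PP_{k-1}$, let $E,F\subset A$ attain the maximum in the definition of the cut. Put
\[
q(a,b,c)=\langle T\chi,\overline\chi\rangle,\qquad\chi=a\one_E+b\one_F+c\one_{A\setminus(E\cup F)},\qquad a,b,c\in\Gamma .
\]
The average of $\overline a\,b\,\big(q(a,b,c)-q(1,1,1)\big)$ over $\Gamma^3$ is $\langle T\one_E,\one_F\rangle$. Hence some choice $\chi=\chi_A$ gives a number $d_A=q(a,b,c)-q(1,1,1)$ with $|d_A|\ge|\langle T\one_E,\one_F\rangle|$.

Any finite family of complex numbers has a subfamily whose sum has modulus at least a quarter of the sum of all the moduli. Choose such a subfamily of the $d_A$. Let $\chi_k=\chi_A$ on the chosen cells and $\chi_k=1$ elsewhere. Comparing this function with the constant function $1$ proves the claim.

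Replacing $\chi_k$ by $\overline{\chi_k}$ shows that $v_k'=(v_{k,3},v_{k,2},v_{k,1})$ also lies in $U_k$. One of the two vectors $\frac12(v_k\pm v_k')\in U_k$, which we call $w_k$, therefore satisfies
\[
|w_{k,1}|\ge\eps/8,\qquad w_{k,3}=\pm w_{k,1}.
\]
Let $t_k=\eps/(8w_{k,1})$, and let $\eps_k=\pm1$ be given. The composition $M_{(\eps_kt_kw_k)}M_{(t_kw_k)}$ multiplies both $f_{k,1}$ and $f_{k,3}$ by $\eps_k(\eps/8)^2$. By \eqref{four} its norm is at most $16\NN^2$. The functions
\[
r_k=\operatorname{Re}\big((1+i)z_k\big)=\tfrac{1+i}2z_k+\tfrac{1-i}2z_k^3
\]
are independent random signs. Applying the composition to $\sum_k d_k(r_1,\dots,r_{k-1})r_k$ gives \eqref{umd} with constant $(32\NN/\eps)^2$.

If $T$ is symmetric, then $v_{k,1}=v_{k,3}$. A single application of \eqref{four}, with $t_k=\eps_k\eps/(4v_{k,1})$, then gives the constant $16\NN/\eps$. Since $N$ and $\eps<\CC_T$ were arbitrary, the theorem follows.
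\end{proof}

Here is an application with no kernel assumption at all. It includes all Carnot groups.

\begin{corollary}\label{groups}
Let $\mathbb G$ be a homogeneous group with dilations $\delta_r$, and let $Df=f\circ\delta_r$ for one $r\ne1$. Let $T$ be bounded on $L^p(\mathbb G)$, commute with left translations, and satisfy $TD=\omega DT$ with $|\omega|=1$. If $T$ is not a multiple of the identity, then $T$ detects UMD.
\end{corollary}

\begin{proof}
With a homogeneous metric and Haar measure, $\mathbb G$ is a doubling metric measure space. Suppose that $\langle T\one_E,\one_F\rangle=0$ for all distinct cubes $E,F$ of the same generation. Then $T\one_E$ is supported in $E$ for each cube $E$, so $T$ is a multiplication operator. By translation invariance it is a scalar, which is excluded.

Hence there are disjoint cubes $E,F$ such that, with $\Omega=E\cup F$, we have $|\langle T\one_E,\one_F\rangle|=\eps\mu(\Omega)$ for some $\eps>0$. By invariance, the same identity holds for every copy $g\,\delta_r^j(\Omega)$, where $g\in\mathbb G$ and $j\in\mathbb Z$. These copies are open and have null boundaries. By Vitali's covering theorem, finitely many disjoint copies fill as large a proportion of any bounded open set as we wish.

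Start with $\G_1=\{\Omega\}$, and obtain $\G_{k+1}$ by filling the two halves of each member of $\G_k$ in this way. We can keep the total measure above $\frac12\mu(\Omega)$ at each step. Then \eqref{nested} gives $\CC_T\ge\eps/2$, and Theorem \ref{cut} applies.
\end{proof}

\subsection{From cuts to packing}

\begin{proposition}\label{packing}
If $T$ is a Calder\'on--Zygmund operator with $\CC_T=0$, then (3) holds.
\end{proposition}

\begin{proof}
Deleting partitions from a chain and using monotonicity of the cut, we can restate the hypothesis as follows.
\begin{equation}\label{few}
\text{For each }\eta>0\text{ there is }N_\eta\text{ such that every chain has fewer than }N_\eta\text{ steps with cut}\ge\eta .
\end{equation}
Both (3a) and (3b) survive enlarging $\F$, so we may treat them separately.

\emph{The kernel condition.} We test on two small separated subcubes, as is customary in necessity arguments; compare \cite{Ste,Hyt,ALS}. By Hyt\"onen and Kairema \cite{HyKa}, there are finitely many further dyadic systems with the following properties. Each generation of each system partitions $S$, the cubes satisfy the ball inclusions in \eqref{cubes}, and every ball lies in a cube of comparable side length from one of the systems.

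Let $\kappa(I)>\eps$, and let $x,y$ witness this. Choose a cube $R=R(I)$ from one of these systems that contains $I$ and $y$ and has $\ell(R)\approx\ell(I)$. Consider the descendants of $R$, $m$ generations down, that contain $x$ and $y$. If $m=m(\eps)$ is large, they are at positive distance. By \eqref{smooth}, when $x$ and $y$ move within them, $K(x,y)$ and $K(y,x)$ change by at most $\eps/(4V(x,y))$. Naming these two cubes $E_R,F_R$ in the appropriate order, we get
\begin{equation}\label{big}
|\langle T\one_{E_R},\one_{F_R}\rangle|\ge\frac{\eps\,\mu(E_R)\mu(F_R)}{4V(x,y)}\ge c\,\mu(R),\qquad c=c(\eps)>0 .
\end{equation}

Sort the cubes $R(I)$ into finitely many classes, according to their system and their generation modulo $m$. Let $\mathcal B$ be one class, let $Q\in\mathcal B$, and let $N=N_{c/2}$. Suppose that $\mathcal B_N(Q)$ covers more than half of $Q$. Choose a finite subfamily $\G_N$ that still does, and let $\G_k$ be its set of ancestors in $\mathcal B_k(Q)$. Then \eqref{nested} and \eqref{big} give a chain on $Q$ with $N$ steps of cut at least $c/2$, contrary to \eqref{few}. Hence $\mathcal B$ is Carleson in its own system, by (C1).

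The map $I\mapsto R(I)$ is boundedly many to one. For $Q\in\D$, the cubes $R(I)$ with $I\subset Q$ descend from boundedly many cubes of measure comparable to $\mu(Q)$. It follows that $\{I:\kappa(I)>\eps\}$ is Carleson.

\emph{The testing condition.} We use Doob's upcrossing argument. Fix $Q\in\D_j$ and $L>j$, and let $\mathbf P$ and $\mathbf E$ refer to normalized measure on $Q$. A dyadic stopping time $\sigma$ with values in $[j,L]$ defines a finite partition $\PP_\sigma$ of $Q$ into cubes, and
\[
\mathbf E\lambda_\sigma=\frac1{\mu(Q)}\sum_{A\in\PP_\sigma}\langle T\one_A,\one_A\rangle .
\]
Let $\sigma\le\tau$, and let $B,B'$ run over the cells of $\PP_\tau$ in $A\in\PP_\sigma$. Then $\sum_{B\ne B'}\langle T\one_B,\one_{B'}\rangle$ is four times the average of $\langle T\one_E,\one_{A\setminus E}\rangle$ over all unions $E$ of these cells. Therefore
\begin{equation}\label{drift}
|\mathbf E\lambda_\tau-\mathbf E\lambda_\sigma|\le4\cut(\PP_\sigma,\PP_\tau).
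\end{equation}

Let $u_k$ be the real or the imaginary part of $\lambda_k$, and let $U$ count its upcrossings of an interval $[a,b]$ during $[j,L]$. Let $\sigma_1\le\tau_1\le\sigma_2\le\cdots$ be the successive times at which $u\le a$ and $u\ge b$, truncated at $L$. At most one upcrossing is left incomplete, so
\[
\sum_{n=1}^N(u_{\tau_n}-u_{\sigma_n})\ge(b-a)\min(U,N)-2\|T\| .
\]
By \eqref{drift} and \eqref{few}, for every $\eta>0$ we have
\[
(b-a)\,\mathbf P(U\ge N)\le4\eta+\frac{(4N_\eta+2)\|T\|}N .
\]
Thus $\mathbf P(U\ge N)\to0$ as $N\to\infty$, uniformly in $Q$ and $L$.

Now define a stopping family $\F^j$. Start with $\D_j$. Whenever $F$ has been selected, select the maximal cubes $F'\subset F$ with $|\lambda(F')-\lambda(F)|>\eps/2$. Between $F$ and $F'$, the real or imaginary part of $\lambda_k$ crosses one of the finitely many intervals $[h\eps/8,(h+1)\eps/8]$, $h\in\mathbb Z$, that lie in $[-\|T\|,\|T\|]$.

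Given $N$, there is therefore an $M$ with the following property. At each point that lies in $M$ stopping cubes below $F$, one of these two parts upcrosses one of these intervals $N$ times after the generation of $F$. Taking $N$ large, we see from (C1) that $\F^j$ is Carleson with a constant independent of $j$. It satisfies (3b) for cubes of generation at least $j$.

Finally, $\D$ is countable, so the indicators of the families $\F^j$ converge pointwise on $\D$ along some sequence $j\to-\infty$. The limit family is Carleson by Fatou's lemma. It satisfies (3b), because each instance of (3b) involves only finitely many cubes.
\end{proof}

\section{Approximation by regular operators}\label{s:reg}

Here we complete the proof of Theorem \ref{structure} by showing that (3) implies (4). Fix integers $k_0<k_1$. Unless otherwise stated, $k$ ranges over $k_0\le k<k_1$ and $I$ ranges over the corresponding cubes. Call an operator depending on $k_0,k_1$ \emph{almost regular} if, for each $\eta>0$, it lies within norm distance $\eta$ of some $R$ with $\|R\|_{\reg}\le C_\eta$, where $C_\eta$ is independent of $k_0,k_1$.

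It suffices to prove that
\begin{equation}\label{telescope}
\E_{k_1}T\E_{k_1}-\E_{k_0}T\E_{k_0}=\sum_k\mathbb D_kT\E_{k+1}+\Big(\sum_k\mathbb D_kT^t\E_k\Big)^t
\end{equation}
is almost regular. To see this, let $k_1\to\infty$ and $k_0\to-\infty$. Then $\E_{k_1}T\E_{k_1}\to T$ strongly. If $\mu(S)=\infty$, then $\E_{k_0}T\E_{k_0}\to0$ strongly. Otherwise this operator is eventually a fixed multiple of $f\mapsto f_S$, which is regular. Along a subsequence, the operators $R$ and their positive majorants converge in the weak operator topology. Both the domination and the distance bound pass to the limit.

Let $b=T\one$ and $e\in\{0,1\}$, and let $f$ be bounded with bounded support. For $I\in\D_k$, write $\E_{k+e}f=f_I+\sum_{J\in\D_{k+e}}(f_J-f_I)\one_J$. Separating $\one_JT\one_J$ from the rest of $T\one_J$ gives
\[
\Delta_IT\E_{k+e}f=f_I\,\Delta_Ib+e\,\Delta_I(\lambda_{k+1}\Delta_If)+\sum_{J\in\D_{k+e}}(f_J-f_I)\,u_{I,J},
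\]
where $u_{I,J}\equiv\Delta_I(\one_{S\setminus J}T\one_J)$. Summing over $I$, we write this as
\[
\sum_k\mathbb D_kT\E_{k+e}=\Pi+e\Lambda+U .
\]
Condition (3) is the same for $T$ and $T^t$. By \eqref{telescope}, it is enough to show that $\Pi$, $\Lambda$ and $U$ are almost regular.

When a family $\F$ contains $\D_{k_0}$, we write $\pi I$ for the nearest ancestor of $I$ in $\F$, allowing $\pi I=I$.

\subsection{The paraproduct}

Put $a_I=\|\Delta_Ib\|_\infty^2$. Since $b\in BMO$, we have $\sum_{I\subset Q}a_I\mu(I)\lesssim\mu(Q)$. Fix $0<\eps<1$. The cubes with $a_I>\eps$ form a Carleson family, and their contribution to $\Pi$ is regular by (C3). We remove those terms and assume from now on that $a_I\le\eps$.

Let $s(I)$ be the sum of $a_Q$ over the cubes $Q\supset I$ of generation at least $k_0$. Let $\F$ consist of $\D_{k_0}$ and of the cubes at which $\lfloor s/\eps\rfloor$ is larger than at the parent. A point $x\in Q$ lies in at most $2+\eps^{-1}\sum_{I\subset Q}a_I\one_I(x)$ members of $\F$ contained in $Q$. So $\F$ is Carleson with constant $O(1/\eps)$. Moreover,
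\begin{equation}\label{corona}
\sum_{\pi I=F}a_I\one_I\le2\eps,\qquad F\in\F .
\end{equation}

Put $P_F=\sum_{\pi I=F}\Delta_I$ and $b^F=\sum_{\pi I=F}\Delta_Ib$. When $\pi I=F$ we have $f_I-f_F=(P_Ff)_I$, and hence
\[
\Pi f=\sum_{F\in\F}f_F\,b^F+\sum_{F\in\F}\sum_{\pi I=F}(P_Ff)_I\,\Delta_Ib .
\]
By \eqref{corona} and Burkholder's square function inequality, $\int|b^F|^4d\mu\lesssim\mu(F)$. The first sum is therefore regular by (C3). By orthogonality, \eqref{corona} and Doob's inequality, the squared $L^2$ norm of the second sum is at most
\[
2\eps\sum_F\big\|\sup_k|\E_kP_Ff|\big\|_2^2\le8\eps\|f\|_2^2 .
\]
Thus $\Pi$ is almost regular.

\subsection{The diagonal part}

Take $\F$ from (3) and add $\D_{k_0}$ to it. Let $\Lambda'=\sum_I\lambda(\pi I)\Delta_I$. Along a branch, the coefficient $\lambda(\pi I)$ changes only at cubes of $\F$. Summation by parts gives
\[
|\Lambda'f|\le\|T\|\Big(\E_{k_1}|f|+2\sum_{F\in\F}\one_F|f|_F\Big),
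\]
so $\Lambda'$ is regular by (C3).

The operator $\Lambda-\Lambda'$ is the orthogonal sum of the blocks $\Delta_I(\lambda_{k+1}-\lambda(\pi I))\Delta_I$. If no child of $I$ is in $\F$, the block has norm at most $\eps$ by (3b). The remaining blocks are indexed by cubes in $\F^{(1)}$, and each is dominated by a multiple of $\one_I|f|_I$. Their sum is regular by (C2) and (C3). Thus $\Lambda$ is almost regular.

\subsection{The off-diagonal part}

For $n\ge1$ and $I\in\D_k$, let $\mathcal N_n(I)$ be the set of $J\in\D_{k+e}$ with
\[
2^{n-1}\le1+d(c_I,c_J)/\ell(I)<2^n .
\]
Split $U=\sum_nU_n$ accordingly. For $J\in\mathcal N_n(I)$ put $w_{I,J}=\mu(J)/\mu(B(c_I,2^n\ell(I)))$. Doubling gives $w_{I,J}\gtrsim_n1$ and
\begin{equation}\label{schur}
\sum_{J\in\mathcal N_n(I)}w_{I,J}\lesssim1,\qquad\sum_{I\in\D_k:\ J\in\mathcal N_n(I)}\mu(I)\,w_{I,J}\lesssim\mu(J).
\end{equation}
Using \eqref{smooth} for large $n$, and the size bound with \eqref{hardy} for the remaining $n$, we also have
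\begin{equation}\label{ubound}
\|u_{I,J}\|_\infty\lesssim2^{-n\alpha}w_{I,J}.
\end{equation}

Define seminorms by
\[
[f]_k^2=\sum_{I\in\D_k}\mu(I)\sum_{J\in\mathcal N_n(I)}w_{I,J}|f_J-f_I|^2 .
\]
We claim that
\begin{equation}\label{shift}
\sum_k[f]_k^2\lesssim n^2\|f\|_2^2 .
\end{equation}
Let $g=\mathbb D_jf$ with $j\in\mathbb Z$. Then $[g]_k=0$ if $j>k$, and $[g]_k\lesssim\|g\|_2$ in all cases by \eqref{schur}. If $j<k$, then $g_I\ne g_J$ only when $I$ and $J$ have different ancestors in $\D_{j+1}$. In that case each of them lies within distance $O(2^n\delta^k)$ of the complement of its ancestor. Since $g$ is constant on those ancestors, \eqref{schur} and \eqref{cubes} give
\[
[\mathbb D_jf]_k\lesssim\min(1,2^n\delta^{k-j})^{\gamma/2}\|\mathbb D_jf\|_2,\qquad j\le k .
\]
These coefficients have sum $O(n)$ over $k-j\ge0$. The seminorms vanish on constants, so \eqref{shift} follows from Young's inequality.

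Orthogonality in $I$, the Cauchy--Schwarz inequality, \eqref{ubound} and \eqref{shift} now yield $\|U_n\|\lesssim n2^{-n\alpha}$. This is summable, so it remains to show that each fixed $U_n$ is almost regular.

Let $m$ be large in terms of $n$, and take $\F$ from (3). The terms of $U_n$ with $I\in\F^{(m)}$ form a regular operator by (C2) and (C3). If $I\notin\F^{(m)}$, then (3a) gives
\[
V(x,y)|K(x,y)|\le\eps\qquad\text{for a.e. }x\in I\text{ and }\delta^m\ell(I)\le d(x,y)\le\delta^{-m}\ell(I).
\]
Estimating the smaller distances by \eqref{hardy}, applied to the children of $I$, we obtain
\[
\|u_{I,J}\|_\infty\lesssim_n(\delta^{m\gamma}+m\eps)\,w_{I,J},\qquad J\in\mathcal N_n(I).
\]
By \eqref{shift}, these terms form an operator of norm $O_n(\delta^{m\gamma}+m\eps)$. This is as small as we please if we choose first $m$ and then $\eps$. The proof of Theorem \ref{structure} is complete. \qed

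\section{A space without the UMD property}\label{s:space}

To prove Theorem \ref{space} we need an interpolation scale in which the UMD constant is large at a small parameter $\theta$, yet under control at $2\theta$. For $0\le\theta\le1$ let $1/q=(1-\theta)/2$, and define finite dimensional lattices by
\[
X_\theta^0=\mathbb C,\qquad X_\theta^{n+1}=(X_\theta^n\oplus_2X_\theta^n)\oplus_qX_\theta^n .
\]
Then $X_0^n$ is a Hilbert space, and $[X_0^n,X_\theta^n]_t=X_{t\theta}^n$ isometrically for the complex method. For a sequence lattice $Z$, let $Z(Y)$ be the space of $Y$-valued sequences with norm $\|(\|y_i\|_Y)_i\|_Z$. In this notation $X_\theta^{m+n}=X_\theta^m(X_\theta^n)$.

The next lemma follows Qiu's iteration \cite{Qiu}. We give the proof because we need the dependence on $\theta$.

\begin{lemma}\label{growth}
There is an absolute constant $c>0$ such that $\beta_2(X_\theta^n)\ge c(1+\theta^2/75)^n$ for $0<\theta\le1/3$.
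\end{lemma}

\begin{proof}
Write $q=2+s$, so that $2\theta\le s\le1$. Put $t=s/20$, $a=\frac12+t$ and $b=\frac12-t$. Choose $y,z\ge0$ such that $(a,0,z)$ and $(b,y,0)$ are unit vectors of $X_\theta^1$. Let $\xi$ take these two values with equal probability, and let $\widetilde\xi=(\frac12,\xi_2,\xi_3)$.

The two vectors have norming functionals $(a^{q-1},0,z^{q-1})$ and $(b,y,0)$. Bernoulli's inequality gives $a^{q-1}\le a-sa(1-a)\le a-0.24s$. Hence
\[
\rho\equiv\mathbf E\|\widetilde\xi\|\ge1+\frac t2(b-a^{q-1})\ge1+\frac{s^2}{300}\ge1+\frac{\theta^2}{75}.
\]

We claim that there are a random unit vector $\eta$ in $X_\theta^n$ and $\sigma$-algebras $\mathcal A_i$, indexed by the coordinates and totally ordered by inclusion, such that $\widetilde\eta=(\mathbf E[\eta_i\mid\mathcal A_i])_i$ has $\mathbf E\|\widetilde\eta\|\ge\rho^n$. This is clear for $n=0$.

Given the claim for $n$, take three independent copies $(\eta^h,(\mathcal A_i^h)_i)$, all independent of $\xi$, and form the unit vector $(\xi_1\eta^1,\xi_2\eta^2,\xi_3\eta^3)$. In the first block use the $\sigma$-algebras $\mathcal A_i^1$. In block $h=2,3$ use $\mathcal A_i^h$ joined with $\xi$ and with everything in the earlier copies. This family is totally ordered. The vector of conditional expectations is $(\frac12\widetilde\eta^1,\xi_2\widetilde\eta^2,\xi_3\widetilde\eta^3)$, whose norm is that of
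\[
\big(\tfrac12\|\widetilde\eta^1\|,\ \xi_2\|\widetilde\eta^2\|,\ \xi_3\|\widetilde\eta^3\|\big)\in X_\theta^1 .
\]
Jensen's inequality, conditionally on $\xi$, shows that its expected norm is at least $\rho^{n+1}$. This proves the claim.

Bourgain's form of Stein's inequality \cite[Theorem 4.2.23]{HNVW} states that, for increasing $\sigma$-algebras and independent auxiliary random signs $r_i$,
\[
\Big\|\sum_ir_i\,\mathbf E[f_i\mid\mathcal A_i]\Big\|_{L^2(X)}\le C\beta_2(X)\Big\|\sum_ir_if_i\Big\|_{L^2(X)},
\]
with $C$ absolute. Apply it with $f_i$ equal to $\eta_i$ times the $i$th unit vector. Signs do not affect the lattice norm, so $\rho^n\le C\beta_2(X_\theta^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{space}]
We may assume that $\|T\|=1$. Fix $B\ge2$. We will find a lattice $X_B$ with
\begin{equation}\label{goal}
\beta_2(X_B)>B\qquad\text{and}\qquad\NN_T(X_B)\le5 .
\end{equation}
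For an $\ell^2$ direct sum, both $\beta_2$ and $\NN_T$ equal the supremum over the summands. The $\ell^2$ sum of $X_2,X_3,\dots$ will therefore prove the theorem.

The number $\beta_2(X_\theta^n)$ is nondecreasing in $n$. Let $n(\theta)$ be the largest $n$ for which it is at most $B$. By Lemma \ref{growth}, $n(\theta)\lesssim_B\theta^{-2}$. Also $n(\theta)\ge1$ for small $\theta$, because $\beta_2(X_\theta^1)\to1$ as $\theta\to0$. So we cannot have $n(\theta)\ge5n(2\theta)$ for all small $\theta=2^{-j}$. There is thus a set $\Theta$ of parameters accumulating at $0$ such that
\[
\beta_2\big(X_\theta^{N(\theta)}\big)>B,\qquad N(\theta)\equiv5n(2\theta),\qquad\theta\in\Theta .
\]

Let $Z$ be the $\ell^2$ sum of the spaces $X_{2\theta}^{n(2\theta)}$ over $\theta\in\Theta$. It is a sequence lattice with $\beta_2(Z)\le B$. By a theorem of Rubio de Francia \cite{Rub}, $Z(Y)$ is UMD whenever $Z$ is a UMD function lattice and $Y$ is UMD. Hence $Y=Z(Z(Z(Z(Z))))$ is UMD, and $H\equiv\NN_T(Y)\in[1,\infty)$ by hypothesis. The space $Y$ contains each $X_{2\theta}^{N(\theta)}$ isometrically, so
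\[
\NN_T\big(X_{2\theta}^{N(\theta)}\big)\le H\qquad\text{for all }\theta\in\Theta .
\]

Choose a regular $R$ with $\|T-R\|\le1/H$, so that $\|R\|\le2$. On $L^2$ with values in a Hilbert space, an operator keeps its scalar norm. Interpolating with \eqref{regular} gives
\[
\NN_R(X_t^n)\le2^{1-t}\|R\|_{\reg}^t\qquad\text{for all }n\text{ and }0<t<1.
\]
Take $\theta\in\Theta$ so small that the right side is at most $3$ for $t\le2\theta$. Put $X_B=X_\theta^{N(\theta)}$, the midpoint between a Hilbert space and $X_{2\theta}^{N(\theta)}$. A second interpolation gives
\[
\NN_T(X_B)\le\NN_R(X_B)+\|T-R\|^{1/2}\,\NN_{T-R}\big(X_{2\theta}^{N(\theta)}\big)^{1/2}\le3+\Big(\frac{H+3}H\Big)^{1/2}\le5 .
\]
This is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{cut} gives (1)$\Rightarrow$(2), and Theorem \ref{structure} gives (2)$\Rightarrow$(3)$\Rightarrow$(4). Calder\'on--Zygmund operators extend to all UMD spaces, so Theorem \ref{space} gives (4)$\Rightarrow$(1) for $p=2$, and hence for all $1<p<\infty$.
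\end{proof}

\section{Concluding remarks}

Neither half of condition (3) can be dropped. For an antisymmetric operator such as the Hilbert transform, $\lambda$ vanishes identically and only the kernel matters. At the other extreme, consider an even, compactly supported convolution kernel on $\mathbb R$, smooth away from the origin, with
\[
K(x)=\frac{\cos(\log\log(1/|x|))}{|x|\log(1/|x|)}\qquad\text{for small }|x| .
\]
Its truncated integrals are bounded, so a weak limit of its truncations is a Calder\'on--Zygmund operator. Condition (3a) holds, since $\kappa(I)>\eps$ in only finitely many generations. However, $\lambda(I)=C-2\sin\log\log(1/\ell(I))+o(1)$ as $\ell(I)\to0$, so (3b) fails. Thus an operator can detect UMD even though its kernel is degenerate at every point.

The square in Theorem \ref{cut} cannot be replaced by a smaller power. Lorist and van Neerven \cite{LoNe} have shown that Bourgain's quadratic bound is sharp already for the Hilbert transform. For symmetric operators, Theorem \ref{cut} gives a linear bound of the kind proved for even multipliers in \cite{GMS}.

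Finally, Theorem \ref{cut} needs neither a kernel nor doubling, and the proof of Theorem \ref{space} uses neither. Both enter through Theorem \ref{structure} and the extension to UMD spaces. We do not know whether conditions (1), (2) and (4) remain equivalent for nondoubling measures, or for kernels satisfying only H\"ormander's condition.

\end{document}
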